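\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\Kn}{\mathrm{Kn}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\sA}{\mathsf A}

\begin{document}

\title[Blow-up for the polyatomic Boltzmann equation]{On blow-up for the polyatomic Boltzmann equation with hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finite-time blow-up for the three-dimensional Boltzmann equation of a polyatomic gas with the hard-sphere cross section and Borgnakke--Larsen energy exchange. The result holds when the number $\delta$ of internal degrees of freedom exceeds $2\sqrt2$, and so includes rigid nonlinear molecules, for which $\delta=3$. The initial datum is a smooth local Maxwellian that is constant outside a ball, no force acts, and the density becomes infinite at one point. The solution follows an implosion of the Euler equations along which the Knudsen number tends to zero.
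\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Boltzmann equation for a polyatomic gas,
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=\frac1\eps Q(f,f),\qquad (t,x)\in[0,T)\times\R^3.
\end{equation}
The state $\zeta=(v,I)\in\R^3\times(0,\infty)$ of a molecule consists of its velocity and its internal energy. If there are $\delta\ge2$ internal degrees of freedom, then $f(t,x,\zeta)$ is a density with respect to $\dd\zeta=I^{\delta/2-1}\dd I\dd v$. We write
\[
e=\tfrac12|v|^2+I,\qquad M_0=\ee^{-e},\qquad \ell=3+\delta .
\]
Molecules meet like hard spheres, at the rate $|v-v_*|$, and share their energy by the rule of Borgnakke and Larsen \cite{BL}. With $\bar v=\frac12(v+v_*)$ and $E=\frac14|v-v_*|^2+I+I_*$, the outgoing states are
\[
v'=\bar v+\sqrt{s_0E}\,\mathbf n,\qquad v_*'=\bar v-\sqrt{s_0E}\,\mathbf n,\qquad I'=s_1E,\qquad I_*'=s_2E .
\]
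Here $\mathbf n$ is uniform on $\mathbb S^2$. Independently, $(s_0,s_1,s_2)$ has density proportional to $s_0(s_1s_2)^{\delta/2-1}$ on the simplex $s_0+s_1+s_2=1$. Writing $\EE$ for the expectation under this law, we set $Q=Q^+-Q^-$, where
\begin{gather*}
Q^+(f,h)=\int|v-v_*|\,\EE[f'h_*']\dd\zeta_*=Q^+(h,f),\\
Q^-(f,h)=f\,\nu[h],\qquad \nu[h]=\int|v-v_*|h_*\dd\zeta_* .
\end{gather*}
The measure $|v-v_*|\dd\zeta\dd\zeta_*$ is a multiple of $E^{\delta+1}\dd E\dd\bar v$ times the same law. Hence collisions are reversible: for functions $F,G$ of $(\zeta,\zeta_*)$,
\begin{equation}\label{eq:rev}
\iint|v-v_*|\,F\,\EE[G']\dd\zeta\dd\zeta_*=\iint|v-v_*|\,G\,\EE[F']\dd\zeta\dd\zeta_* .
\end{equation}
Mass, momentum and energy are conserved, and the $H$-theorem holds. The equilibria are the Maxwellians, which are the integrable exponentials of linear combinations of $1,v,e$.

This model is standard in simulations of rarefied gases \cite{Bird}. The mathematical theory of Borgnakke--Larsen operators, for various cross sections, goes back to \cite{BDLP}. Gamba and Pavi\'c-\v Coli\'c \cite{GP} solved the spatially homogeneous problem, Bernhoff \cite{Be} studied the linearized operator, and Duan and Li \cite{DL} obtained global solutions near equilibrium. As for monatomic gases, it has been open whether large smooth inhomogeneous data stay smooth.

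Two recent papers answer this question for monatomic gases whose collision rate is $|v-v_*|^\gamma$ with $\sqrt3<\gamma\le2$. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} proved blow-up for the Landau equation. Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} did so for the cut-off Boltzmann equation. In both works the solution stays close to the Maxwellian of a smooth Euler implosion. Golding, Henderson and Silvestre \cite{GHS} showed that the known smooth monatomic implosions cannot be used in this way when $\gamma<\sqrt3$. This excludes hard spheres, for which $\gamma=1$.

Smooth implosions were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Their profiles have similarity exponents near the end of the admissible range, and exist provided that a certain series does not vanish; this condition was tested numerically. Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG} constructed a profile for every adiabatic exponent, and a sequence approaching the endpoint for the exponent $7/5$. The exponent $5/3$ is treated in \cite{SWWZ}.

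We show that internal energy removes the obstruction for hard spheres. We know of no earlier blow-up result for a polyatomic Boltzmann equation. For $p>0$ let
\[
\cH=L^2\big((1+e)^p\dd\zeta\big),\qquad \cH_\pm=L^2\big(\langle v\rangle^{\pm1}(1+e)^p\dd\zeta\big).
\]
A solution is called \emph{regular} on $[0,T)$ if, for all $k$ and all $t_1<T$,
\[
f-M_0\in C([0,t_1];H^k_x\cH)\cap L^2(0,t_1;H^k_x\cH_+).
\]

\begin{theorem}\label{thm:main}
Let $\delta>2\sqrt2$. There are $r>1+1/\ell$, $p>0$ and $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$ and $0<T\le\eps^2$. There is a local Maxwellian $f_0$, with smooth parameters and positive density and temperature, which equals $M_0$ for $|x|\ge2$ and has these properties.
\begin{enumerate}
\item Equation \eqref{eq:B} has a unique regular solution on $[0,T)$ with $f(0)=f_0$. It is positive, and every derivative $\partial_x^\alpha\partial_v^\beta(f-M_0)$ belongs to $C([0,T);L^2_x\cH)$.
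\item Let $M$ be the Maxwellian \eqref{eq:M} of the imploding flow, and let $\eta=\ell(r-1)-1>0$. For $|x|\le1$,
\[
\int|f-M|\dd\zeta\le C\eps^{1/2}\big(|x|+(T-t)^{1/r}\big)^{\eta/2}\int M\dd\zeta .
\]
\item The density $\rho_f=\int f\dd\zeta$ is bounded for $|x|\ge1$, and
\[
\rho_f(t,x)\asymp\big(|x|+(T-t)^{1/r}\big)^{-\ell(r-1)}\qquad(|x|\le1).
\]
Moreover, $(T-t)^{\ell(r-1)/r}\rho_f(t,0)$ has a positive limit as $t\uparrow T$.
\end{enumerate}
\end{theorem}

Since $f/\eps$ solves \eqref{eq:B} with $\eps=1$, the theorem gives blow-up for every value of $\eps$.

\begin{remark}[The range of $\delta$]
At distance $d$ from the singularity, an isentropic implosion has thermal speed $d^{1-r}$ and density $d^{-\ell(r-1)}$. The mean free path of hard spheres is inversely proportional to the density, so the local Knudsen number is $\eps d^{\,\ell(r-1)-1}$. The profile can cross the sonic point smoothly only if $r-1\le2/(1+\sqrt\ell)^2$. Thus we need
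\[
\frac{2\ell}{(1+\sqrt\ell)^2}>1,\qquad\text{that is,}\qquad\delta>2\sqrt2 .
\]
For $\delta=3$ the admissible window is $7/6<r<1.1681$. The profiles must therefore be taken near the endpoint, which is why we construct them here. The theorem says nothing about monatomic or diatomic hard spheres, and we do not claim that the singularity is stable.
\end{remark}

\noindent\textbf{Ideas of proof.}
\begin{enumerate}
\item[(i)] \emph{The velocity weight.} The central tool is the weight of \cite{JSWZZ}. It is Maxwellian up to an energy $\Lambda$ and has a polynomial tail of fixed order beyond, with $\Lambda$ growing logarithmically as the local Knudsen number decreases. We prove the coercivity and bilinear estimates for the polyatomic operator. The collision frequency $\langle v\rangle$ does not control $I$, and an auxiliary factor in the Cauchy--Schwarz inequality compensates for this.
\item[(ii)] \emph{The profile.} As in \cite{MRRS,BCG}, we shoot between consecutive resonances at the sonic point. This requires the signs of the resonant coefficients. We show that they are values of one analytic function, which has no zeros near the endpoint. The proof uses separatrices of a complex unfolding of a saddle-node, in the spirit of \cite{Gl,Ro}, and involves no numerical computation.
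\item[(iii)] \emph{The energy.} At top order we estimate the sum of the macroscopic and microscopic derivatives, as in \cite{JSWZZ}. High derivatives of the macroscopic part are damped by a spatial weight of the type used in \cite{CCSV,BCGJVY}.
\item[(iv)] \emph{The initial data.} We add a first Chapman--Enskog correction and remove finitely many unstable modes in the linear problem. The nonlinear problem is then solved by contraction.
\end{enumerate}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:road} states four propositions and deduces Theorem~\ref{thm:main}. The profile is constructed in Section~\ref{sec:profile}, and the collision estimates are proved in Section~\ref{sec:coll}. Section~\ref{sec:euler} treats the linearized Euler equations. Sections~\ref{sec:energy} and \ref{sec:modes} solve the linear kinetic problem.

\medskip
\noindent\textbf{Notations and conventions.} We write $D=\partial_t+v\cdot\nabla$ and $\nabla=\nabla_x$. Derivatives in $(t,x)$ are taken at fixed $\zeta$. The tensor $\nabla^k$ contains all ordered derivatives of order $k$, and repeated indices are summed. Constants do not depend on $\eps$ or $T$, except in statements about a fixed interval $[0,t_1]$. A function is \emph{invariant} if it is unchanged under $(x,v)\mapsto(Ox,Ov)$ for all $O\in SO(3)$.

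\section{A road map of the proof}\label{sec:road}

\subsection{Imploding solutions of the Euler equations}
Consider a flow with temperature $\theta^2$ and density proportional to $\theta^\ell$. Its sound speed is $c_{\rm s}=\sqrt{1+2/\ell}\,\theta$, and the Euler equations read
\[
\partial_tu+u\cdot\nabla u+\ell c_{\rm s}\nabla c_{\rm s}=0,\qquad \partial_tc_{\rm s}+u\cdot\nabla c_{\rm s}+\ell^{-1}c_{\rm s}\operatorname{div}u=0 .
\]
Put $\varkappa=r-1$, $y=x/(T-t)^{1/r}$ and $Z=|y|$. The fields
\begin{equation}\label{eq:ansatz}
u=\frac{(T-t)^{-\varkappa/r}}r\big(\cV(Z)-Z\big)\frac yZ,\qquad c_{\rm s}=\frac{(T-t)^{-\varkappa/r}}r\,\cC(Z)
\end{equation}
solve them if
\begin{equation}\label{eq:ODE}
\cV\cV'+\ell\cC\cC'=(1-\varkappa)\cV+\varkappa Z,\qquad \cV'+\ell\cV\frac{\cC'}{\cC}=3-\ell\varkappa-\frac{2\cV}Z .
\end{equation}

\begin{proposition}\label{prop:profile}
Let $\ell>3$. There are values of $\varkappa$ arbitrarily close to $2/(1+\sqrt\ell)^2$, and below it, for which \eqref{eq:ODE} has a solution with the following properties.
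\begin{enumerate}
\item[(a)] $\cV/Z$ and $\cC$ are positive smooth functions of $Z^2\in[0,\infty)$.
\item[(b)] For large $Z$, both $\cV/Z-1$ and $\cC/Z$ are analytic functions of $Z^{-r}$ that vanish at $0$. The zero of the second is simple.
\item[(c)] For some $Z_{\rm s}>0$ we have $(\cV/\cC)'>0$ on $[0,Z_{\rm s}]$ and $\cV>\cC$ on $(Z_{\rm s},\infty)$.
\end{enumerate}
\end{proposition}

Since $\delta>2\sqrt2$, we can fix such a profile with $\eta=\ell\varkappa-1\in(0,1)$. Let $\lambda_j=\cV+j\cC$ for $j=0,\pm1$. We need a positive radial function $\phi(y)\asymp\langle y\rangle$ such that
\begin{equation}\label{eq:phi}
\lambda_j'-\lambda_j\phi'/\phi\ge c\langle Z\rangle^{-r},\qquad j=0,\pm1 .
\end{equation}
Choose $Z_{\rm s}<Z_1'<Z_1$ with $(\cV/\cC)'>0$ on $[0,Z_1]$. On $[0,Z_1]$ the choice $\phi'/\phi=\cC'/\cC$ works, because the left side is then $\cC(\cV/\cC)'$. On $[Z_1',\infty)$ we have $\lambda_j\ge cZ$ and $\lambda_j'-\lambda_j/Z=O(Z^{-r})$, so $\phi'/\phi=Z^{-1}-AZ^{-1-r}$ works for large $A$. We join the two choices of $\phi'/\phi$ by a partition of unity on $[Z_1',Z_1]$.

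Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. From now on $(u,\theta)$ denotes the truncation $(\chi u,\chi\theta+1-\chi)$ of \eqref{eq:ansatz}. Set
\begin{equation}\label{eq:M}
\hat\zeta=(\hat v,\hat I)=\Big(\frac{v-u}\theta,\frac I{\theta^2}\Big),\qquad \hat e=e(\hat\zeta),\qquad M=\ee^{-\hat e}.
\end{equation}
The local length, rate and Knudsen number are
\[
d=\chi\,(T-t)^{1/r}\phi(y)+1-\chi,\qquad \omega=d^{-r},\qquad \Kn=\eps d^{\eta}.
\]
For $Z\ge Z_1$ and $|x|\le1$, each of $u,\theta,d$ is a power of $|x|$ times a smooth function of $(T-t)|x|^{-r}$ and $x/|x|$. Hence $\theta\asymp\omega d$, $\eps^{-1}\theta^{\ell+1}\asymp\omega/\Kn$, and
\begin{equation}\label{eq:symbol}
\theta^{-1}|\partial_t^i\nabla^j(u,\theta)|+d^{-1}|\partial_t^i\nabla^jd|\le C_{i,j}\,\omega^id^{-j}.
\end{equation}

\subsection{Velocity weights and collision estimates}
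For $\Lambda\ge p$ define
\[
\Phi(e)=\begin{cases}e,&e\le\Lambda,\\ \Lambda+p\log(e/\Lambda),&e\ge\Lambda,\end{cases}\qquad w=\ee^{-\Phi(e)/2}.
\]
Let $\langle h_1,h_2\rangle=\int h_1h_2w^{-2}\dd\zeta$, with norm $|h|$, and let $|h|_\pm=|\langle v\rangle^{\pm1/2}h|$. Let $\Psi=(\Psi_{\rm p},\Psi_1,\Psi_2,\Psi_3,\Psi_{\rm s})$ consist of the orthogonal functions $e$, $v_i$ and $e-\frac{\ell+2}2$, normalized in $L^2(M_0\dd\zeta)$. For $W\in\R^5$ put
\[
JW=M_0\Psi\cdot W,\qquad \Pi h=\int\Psi h\dd\zeta,\qquad Lh=-Q(M_0,h)-Q(h,M_0).
\]
Then $\Pi J=1$, $LJ=0$ and $\Pi L=0$.

\begin{proposition}\label{prop:coll}
There are $p$ and $\Lambda_0$ such that, uniformly for $\Lambda\ge\Lambda_0$,
\begin{align}
\langle Lh,h\rangle&\ge c_0|h|_+^2\qquad\text{if }\Pi h=0,\label{eq:coer}\\
2\langle Q^+(M_0,h),h\rangle&\le\tfrac14\langle\nu[M_0]h,h\rangle+C|h|^2,\label{eq:gain}\\
|Q^\pm(h_1,h_2)|_-&\le C\Lambda^{\ell/2}\big(|h_1|_+|h_2|+|h_1||h_2|_+\big),\label{eq:bil}\\
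|\langle h,JW\rangle-\Pi h\cdot W|&\le C\ee^{-\Lambda/4}|h|_-|W|.\label{eq:orth}
\end{align}
Moreover, $\int(1+e)^{3/2}|h|\dd\zeta\le C|h|$ and $|\Pi h|\le C|h|_-$.
\end{proposition}

At each point $(t,x)$ we use $w$, $J$, $\Pi$ and these norms in the variable $\hat\zeta$, with
\[
\Lambda=(\log\Kn)^2 .
\]
There $L$ denotes $-Q(M,\cdot)-Q(\cdot,M)$. The change of variables multiplies $\eps^{-1}Q$ by $\theta^{\ell+1}$. The condition $\Pi h=0$ says that the moments of $h$ against $1,v,e$ vanish. It does not depend on $(t,x)$, so it is preserved by differentiation. Since $(1+e)\Phi'(e)\le2\min\{1+e,\Lambda\}$ and $0\le\partial_\Lambda\Phi\le\mathbf 1_{e>\Lambda}$, \eqref{eq:symbol} gives
\begin{equation}\label{eq:Dw}
d|\nabla\log w|\le C\Lambda,\qquad |D\log w|\le C\omega\langle\hat v\rangle\min\{1+\hat e,\Lambda\}.
\end{equation}
For $t\le t_1<T$ the three norms are uniformly equivalent to those of $\cH$ and $\cH_\pm$. We write $[h]_k=\sum_{j\le k}d^j|\nabla^jh|$, and similarly $[h]_{k,\pm}$ and $[W]_k$.

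\subsection{The Euler linearization}
Set $\sA^i=\Pi v_iJ$ and $\mathsf B=\Pi(DJ)$. A Gaussian computation gives $\sA^i=u_i+c_{\rm s}\mathsf E^i$. Here $\mathsf E^i$ is the symmetric matrix with entries $1$ in the positions $({\rm p},i)$ and $(i,{\rm p})$, and $0$ elsewhere. If $h$ is invariant, then $W=\Pi h$ is \emph{radial}: $W_{\rm p}$ and $W_{\rm s}$ are radial functions, and $(W_1,W_2,W_3)$ is a radial vector field.

Let $\tau=-r^{-1}\log(T-t)$ and $B=\{|y|<Z_1\}$. On $B$,
\[
r(T-t)\big(\partial_t+\sA^i\partial_i+\mathsf B\big)=\partial_\tau-\mathcal L,\qquad \mathcal L=-\bar\sA^i\partial_{y_i}-\bar{\mathsf B}(y),
\]
where $\bar\sA^i=\cV y_i/Z+\cC\mathsf E^i$, and $\bar{\mathsf B}$ is smooth and independent of $\tau$.

\begin{proposition}\label{prop:euler}
For all large $k$, the operator $\mathcal L$ generates a strongly continuous semigroup on $H^k_{\rm rad}(B)$. For all $\kappa\in(0,1)$ outside a discrete set, there is a finite-rank projection $P_{\rm u}$ commuting with the semigroup such that, for $\tau\ge0$,
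\[
\|\ee^{\tau(\mathcal L+\kappa)}(1-P_{\rm u})\|+\|\ee^{-\tau(\mathcal L+\kappa)}P_{\rm u}\|\le C\ee^{-c\tau}.
\]
\end{proposition}

\subsection{The linear problem and the choice of the initial data}
For an integer $K$ and $b\in(2/3,1)$, put $\Omega=\Kn^{-2b}d^{-3}$ and
\begin{align*}
\|R\|_X^2&=\sup_{t<T}\int[R]_K^2\,\Omega\dd x+\iint\omega[R]_{K,+}^2\,\Omega\dd x\dd t,\\
\|\cG\|_Y^2&=\iint\omega^{-1}\big([\Pi\cG]_K^2+\Kn^{2/3}[\cG]_{K,-}^2\big)\Omega\dd x\dd t,\\
\|R\|_{\rm in}^2&=\int\Lambda^{(\ell+1)K}[R]_K^2\,\Omega\dd x\Big|_{t=0},\qquad \|W\|_*^2=\int[W]_K^2\,\Omega\dd x\Big|_{t=0}.
\end{align*}
Elements of $X$ and $Y$ are invariant. Elements of $X$ are also continuous in time with values in $H^K_x\cH$.

\begin{proposition}\label{prop:linear}
There are $K\ge6$, $b\in(2/3,1)$ and a finite-dimensional space $\mathcal Z$ of smooth radial fields of $y$, supported in $\{|y|<2Z_1\}$, such that the following holds for small $\eps$ and $T$. For $\cG\in Y$ and invariant $R_{\rm in}$ with $\|R_{\rm in}\|_{\rm in}<\infty$, there is a unique pair $(W_{\rm in},R)\in\mathcal Z\times X$ with
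\begin{equation}\label{eq:lin}
DR+\eps^{-1}LR=\cG,\qquad R(0)=JW_{\rm in}+R_{\rm in}.
\end{equation}
It satisfies $\|W_{\rm in}\|_*+\|R\|_X\le C(\|\cG\|_Y+\|R_{\rm in}\|_{\rm in})$.
\end{proposition}

\subsection{Proof of the main theorem}
\emph{Step 1: the corrector.} Define $F$ by
\[
\eps^{-1}LF=-(1-J\Pi)DM,\qquad\Pi F=0 .
\]
By \eqref{eq:coer} and the Lax--Milgram lemma, this equation can be solved up to an error in $w^2\operatorname{span}\Psi$. The error has zero moments, so it vanishes. Thus $L$ is a smooth family of isomorphisms between the zero-moment subspaces of $\cH_+$ and $\cH_-$. Differentiating the equation and using \eqref{eq:symbol}, \eqref{eq:coer} and \eqref{eq:bil}, we get
\[
|\partial_t^i\nabla^jF|_+\le C\Lambda^C\Kn\,\omega^id^{-j},\qquad F=0\ \text{ for }|x|\ge2 .
\]
In particular $[DF]_{K,-}\le C\Lambda^C\Kn\,\omega$. For every $\alpha>0$, the integrals of $d^{\alpha-3}\dd x$ and of $\omega d^{\alpha-3}\dd x\dd t$ over $\{|x|\le2\}$ are bounded. Hence
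\[
\|F\|_X^2+\|F(0)\|_{\rm in}^2+\|DF\|_Y^2\le C\eps^{1-b}.
\]
The Euler equations give $\Pi DM=0$ outside $\{1\le|x|\le2\}$. On that annulus $\Pi DM$ is bounded with all its derivatives. Since $T\le\eps^2$, we get $\|J\Pi DM\|_Y^2\le CT\eps^{-2b}\le C\eps^{2-2b}$.

\emph{Step 2: the fixed point.} The function $f=M+F+R$ solves \eqref{eq:B} with the datum $f_0=M(0)\ee^{\Psi\cdot W_{\rm in}}$ if \eqref{eq:lin} holds with
\begin{equation}\label{eq:fix}
\begin{aligned}
\cG&=-J\Pi DM-DF+\eps^{-1}Q(F+R,F+R),\\
R_{\rm in}&=M(0)\big(\ee^{\Psi\cdot W_{\rm in}}-1-\Psi\cdot W_{\rm in}\big)-F(0).
\end{aligned}
\end{equation}
At fixed time, cover $\R^3$ with bounded overlap by balls $B'$ of radius comparable to $d$, on which $d$ is comparable to a constant. By \eqref{eq:Dw}, $d\big|\nabla|h|\big|\le d|\nabla h|+C\Lambda|h|$. The embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$ then give
\begin{equation}\label{eq:sob}
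\sup_{B'}[h]_j^2\le C\Lambda^4\int_{B'}[h]_{j+2}^2\,d^{-3}\dd x,
\end{equation}
and the same holds for the norms $|\cdot|_+$. Apply Leibniz's rule, \eqref{eq:bil} and \eqref{eq:sob} on each ball. On one factor use $\int_{B'}[R]_K^2d^{-3}\dd x\le C\Kn^{2b}\|R\|_X^2$, and then sum over the balls. Since the symmetrized collision term has zero moments, we obtain
\[
\eps^{-1}\|Q(R_1,R_2)+Q(R_2,R_1)\|_Y\le C\sup\big(\Lambda^C\Kn^{b-2/3}\big)\|R_1\|_X\|R_2\|_X .
\]
The supremum tends to zero with $\eps$.

If $\|W_{\rm in}\|_*\le1$, then $[W_{\rm in}]_K\le C\Kn^b$, because $\mathcal Z$ is finite dimensional. So $f_0$ is a smooth local Maxwellian. The first term of $R_{\rm in}$ is quadratic in $W_{\rm in}$, and its scaled derivatives decay like $\ee^{-3\hat e/4}$. Its norm $\|\cdot\|_{\rm in}$ and its Lipschitz constant are therefore at most $C\sup(\Lambda^C\Kn^b)$. Hence Proposition~\ref{prop:linear} and \eqref{eq:fix} define a contraction of the unit ball of $\mathcal Z\times X$ when $\eps$ is small.

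For the fixed point, \eqref{eq:sob} shows that $h=f-M$ satisfies
\begin{equation}\label{eq:small}
\Lambda^\ell|h|\le C\Kn^{1/2},\qquad \sup_x|h|_+\in L^2(0,t_1)\quad(t_1<T).
\end{equation}
Since $\int M\dd\zeta$ is a constant multiple of $\theta^\ell$, this proves (2) and (3).

\emph{Step 3: regularity, uniqueness and positivity.} Fix $t_1<T$. For a weight $\varpi(t,x)>0$, integration by parts gives
\begin{equation}\label{eq:id}
\frac12\frac{\dd}{\dd t}\int\varpi|g|^2\dd x=\int\varpi\Big\langle Dg+\tfrac12gD\log(\varpi\theta^{-\ell}w^{-2}),\,g\Big\rangle\dd x .
\end{equation}
Splitting $g=J\Pi g+(1-J\Pi)g$ and using \eqref{eq:coer}, \eqref{eq:bil} and \eqref{eq:orth}, we find
\begin{equation}\label{eq:gard}
\eps^{-1}\langle Lg,g\rangle\ge\omega\Kn^{-1}\big(c|g|_+^2-C|g|^2\big).
\end{equation}
This absorbs the weight term in \eqref{eq:id}, by \eqref{eq:Dw} and because $\Lambda\Kn$ is small. Suppose that $h_1,h_2$ satisfy \eqref{eq:small} and that
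\begin{equation}\label{eq:pert}
Dg+\eps^{-1}Lg=\eps^{-1}\big(Q(h_1,g)+Q(g,h_2)\big)+S .
\end{equation}
Then \eqref{eq:bil} and Gr\"onwall's inequality bound $g$ in $L^\infty_tL^2_x\cH\cap L^2_{t,x}\cH_+$ by its initial value and by the norm of $S$ in $L^2_{t,x}\cH_-$.

The difference of two regular solutions solves \eqref{eq:pert} with $S=0$. A continuity argument in time gives uniqueness.

Next, $Dh+\eps^{-1}Lh=\eps^{-1}Q(h,h)-DM$, and $Q$ commutes with translations in $x$ and $v$. A difference quotient of a derivative of $h$ solves \eqref{eq:pert}, where $h_1,h_2$ are $h$ and a small translate of $h$. We argue by induction on the number of $v$-derivatives and, for each such number, on the number of $x$-derivatives. Then $S$ contains only derivatives that are already controlled, and it is bounded by \eqref{eq:bil} and \eqref{eq:sob}. This proves the regularity in (1).

Finally, the negative part of $f$ satisfies $f_-\le|h|$ pointwise and
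\[
Df_-+\eps^{-1}\nu[f]f_-\le2\eps^{-1}Q^+(M+h_{\rm abs},f_-),
\]
where $h_{\rm abs}$ is the absolute value of $h$. By \eqref{eq:small}, $\nu[f]\ge\frac34\nu[M]$. So \eqref{eq:id}, \eqref{eq:gain}, \eqref{eq:bil} and Gr\"onwall's inequality give $f_-=0$. Then $Df\ge-C\langle v\rangle f$ on $[0,t_1]$, and $f>0$. \qed

\section{Construction of the Euler profile}\label{sec:profile}

The notation of this section is local to it.

\subsection{The phase plane}
Put $\xi=Z/\cV$, $m=\cC^2/\cV^2$ and
\[
N=(3-\ell\varkappa)\xi-2,\qquad P=(1-\varkappa)\xi+\varkappa\xi^2,\qquad q=P-N .
\]
Then \eqref{eq:ODE} is equivalent to
\begin{equation}\label{eq:plane}
Z\xi'=\xi(1-A),\qquad Zm'=\frac{2m}\ell\big(N-(\ell+1)A\big),\qquad A=N-\frac q{m-1}.
\end{equation}
We use the parameter $a\in(0,\sqrt\ell)$, with
\[
\varkappa=\frac{2a}{(1+a)(a+\ell)},\qquad q=\varkappa(\xi-\xi_2)(\xi-\xi_3),\qquad \xi_2=1+a,\quad\xi_3=1+\frac\ell a .
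\]
As $a\uparrow\sqrt\ell$, $\varkappa$ increases to $2/(1+\sqrt\ell)^2$. Define $\xi_1$ and $\xi_5$ by $N(\xi_1)=1$ and $N(\xi_5)=\ell+1$. We have $N(\xi_2)=P(\xi_2)>1$ and
\[
N(\xi_2)-\ell-1=\frac{3a^2-\ell^2}{a+\ell}<0,\qquad N(\xi_3)-\ell-1=\frac{\ell(3-a^2)}{a(1+a)} .
\]
Thus $\xi_1<\xi_2<\xi_{\rm s}:=\min\{\xi_3,\xi_5\}$, and $\xi_3<\xi_5$ exactly when $a>\sqrt3$.

Multiplying the field \eqref{eq:plane} by $m-1$ gives a polynomial field. For $\xi>\xi_1$ it reads
\begin{equation}\label{eq:des}
\dot\xi=-\xi(N-1)(m-m_1),\qquad \dot m=-2mN(m-m_2),
\end{equation}
where
\[
m_1=1+\frac q{N-1},\qquad m_2=1+\frac{(\ell+1)q}{\ell N},\qquad F:=m_2-m_1=\frac{q\,(N-\ell-1)}{\ell N(N-1)} .
\]
At a zero of $F$, the Jacobian is $\left(\begin{smallmatrix}\alpha m_1'&-\alpha\\ \beta m_2'&-\beta\end{smallmatrix}\right)$ with $\alpha,\beta>0$. Its determinant is $\alpha\beta F'$, and an eigenvalue $\lambda$ has an eigenvector of slope $m_1'-\lambda/\alpha$.

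At $P_2=(\xi_2,1)$ we have $m_1'<m_2'<0$. So $P_2$ is a stable node with distinct eigenvalues. The weak direction has slope in $(m_1',0)$, and the strong direction has positive slope. Let $\gamma>1$ be the ratio of the eigenvalues. The function $1/\gamma$ extends analytically to $a=\sqrt\ell$ and vanishes there. Hence $\gamma$ increases to $\infty$ for $a$ near $\sqrt\ell$.

Consider the regions
\[
\cO_-=\{\xi_1<\xi<\xi_2,\ m_2<m<m_1\},\qquad \cO_+=\{\xi_2<\xi<\xi_{\rm s},\ m_1<m<1\}.
\]
On $(\xi_1,\xi_2)$ the function $m_2$ is decreasing, and on $(\xi_2,\xi_{\rm s})$ we have $m_1<m_2<1$. The signs in \eqref{eq:des} then show that both regions are forward invariant. In $\cO_-$ we have $\dot\xi>0>\dot m$, and in $\cO_+$ we have $\dot\xi<0$. All orbits in $\cO_\pm$ therefore converge to $P_2$, and they do so in the weak direction.

Two orbits matter. In the variables $(\xi,1/m)$, system \eqref{eq:plane} has a saddle at $(\xi_1,0)$, with eigenvalues $-3$ and $2$. Its unstable orbit with $m>0$ is analytic in $Z^2$, and $1/m\sim cZ^2$ along it. This gives Proposition~\ref{prop:profile}(a) near $Z=0$. The orbit has $\xi'>0$ for small $Z$ because $q(\xi_1)>0$, so it enters $\cO_-$. We call it the \emph{inner orbit}.

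For $a\ne\sqrt3$, the point $(\xi_{\rm s},m_1(\xi_{\rm s}))$ is a saddle of \eqref{eq:des}, because $F'(\xi_{\rm s})<0$. Its unstable direction has slope less than $m_1'$. When $\xi_{\rm s}=\xi_3$ this slope is positive, since $m_2'(\xi_3)>0$. So one unstable branch lies in $\cO_+$ and ends at $P_2$. We call it the \emph{separatrix}.

\subsection{The connection function}
We use the Poincar\'e--Dulac theorem with parameters \cite[\S\S24, 36]{Ar}. For $a$ near any $a_0$, there are analytic coordinates $(X,Y)$ at $P_2$, depending analytically on $a$, in which the orbits solve
\[
X\frac{\dd Y}{\dd X}=\gamma Y+\sigma(a)X^n .
\]
Here $\sigma\equiv0$ unless $\gamma(a_0)$ is an integer $n$. We fix the linear parts of $X$ and $Y$ analytically in $a$, so that $X>0$ on $\cO_-$ and $\partial_mY>0$. For $\gamma\notin\mathbb N$, the orbits with $X\ne0$ are
\begin{equation}\label{eq:orbits}
Y+\frac{\sigma X^n}{\gamma-n}=\mathsf c\,|X|^\gamma .
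\end{equation}
The constant $\mathsf c$ does not depend on the chart, because linearizing coordinates with a given linear part are unique. The value $\mathsf c=0$ gives the only analytic invariant curve tangent to the weak direction.

For orbits with $X<0$, \eqref{eq:orbits} shows that $\mathsf S=\mathsf c\sin\pi\gamma$ is analytic in $a$ and in the initial point. This remains true at $\gamma=n$, where $\mathsf S=\pi\sigma$ and the orbits are $Y=X^n(\text{const}+\sigma\log|X|)$. In every case, $\mathsf S=0$ if and only if the orbit continues analytically through $P_2$.

Let $\mathsf s(a)$ be the value of $\mathsf S$ on the separatrix. It is analytic on $(0,\sqrt3)$ and on $(\sqrt3,\sqrt\ell)$.

\begin{lemma}\label{lem:small-a}
$\mathsf s(a)\ne0$ for small $a$.
\end{lemma}
\begin{proof}
At $a=0$ we have $q=2-2\xi$ and $N=3\xi-2$, both eigenvalues equal $-2$, and the line $\xi=1$ is invariant. Put $y=m-1$ and $\xi=\xi_2+yU$. The orbits then solve $yU'=g(y,U,a)$, where $g$ is analytic near the origin and $g(y,0,0)=0$. The weak direction is a zero $U_a$ of $g(0,\cdot,a)$. As $a\to0$, we have $U_a\to0$ and $\partial_Ug(0,U_a,a)=\gamma-1\to0$.

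The operator $y\partial_y-(\gamma-1)$ has a uniformly bounded inverse on bounded holomorphic functions that vanish at $0$. By contraction, the analytic solution with $U(0)=U_a$ exists on a fixed disc and tends to $0$ as $a\to0$. By continuous dependence, the analytic curve follows the line $\xi=1$ down to $m=1/4$ when $a$ is small.

On $\cO_+$, however,
\[
m>m_1=\frac{P-1}{N-1}>\frac{\xi-1}{3(\xi-1)}=\frac13 .
\]
So the separatrix is not part of the analytic curve.
\end{proof}

\subsection{Two confluences}
Two zeros of $F$ merge at $a=\sqrt3$, namely $\xi_3$ and $\xi_5$, and two merge at $a=\sqrt\ell$, namely $\xi_2$ and $\xi_3$. In each case their difference has a simple zero in $a$. With $m=m_1+FU$, the orbits solve
\[
FU'=\Gamma(1-U^{-1})-m_1'-F'U,\qquad \Gamma=\frac{2mN}{\xi(N-1)} .
\]
At the double zero, $\xi(N-1)(\Gamma-m_1')=2N-\xi q'>0$. Indeed, $q'=0$ if $a=\sqrt\ell$, and $\xi_3q'(\xi_3)=2\xi_3/\xi_2-2<2\ell$ if $a=\sqrt3$. So the right side has a zero $U_*>0$, at which its derivative in $U$ is positive.

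Let $z$ be a multiple of the displacement of $\xi$ from the midpoint of the two zeros. We take a negative multiple for $a$ near $\sqrt3$ and a positive one for $a$ near $\sqrt\ell$. The zeros are then $z=\pm\mu$, where $\mu$ is an analytic parameter that replaces $a$, and the saddle is at $z=|\mu|$. Write $U$ for $U-U_*$. For a suitable size of the multiple, the equation becomes
\begin{equation}\label{eq:sn}
(z^2-\mu^2)\,\partial_zU=-U+g(z,U,\mu),\qquad g(0)=\partial_Ug(0)=0,
\end{equation}
with $g$ holomorphic.

Fix a small $\varrho\in(0,U_*)$. Then $|g|\le\varrho/4$ and $|\partial_Ug|\le1/4$ for $|U|\le\varrho$ and small $|z|,|\mu|$. Put $z=\mu\coth\mu s$, so that \eqref{eq:sn} becomes $\partial_sU=U-g$. Fix a large $s_0$. For small $|\mu|$, the bounds on $g$ apply whenever $s$ is at distance at least $s_0$ from the poles $i\pi\mu^{-1}\mathbb Z$. On a ray $s+\ee^{i\vartheta}\R_+$ of such points, with $|\vartheta|\le\pi/4$, there is exactly one solution with $|U|\le\varrho$. It is the fixed point of the contraction
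\begin{equation}\label{eq:int}
U(s)=\int_0^{\ee^{i\vartheta}\infty}\ee^{-s'}g\big(z(s+s'),U(s+s'),\mu\big)\dd s',
\end{equation}
and it satisfies $|U|\le\varrho/2$. For real $\mu\ne0$ and $\vartheta=0$, a real solution of this kind describes an unstable branch of the saddle. On the side facing $P_2$, this branch is the separatrix.

\begin{lemma}\label{lem:watson}
$\mathsf s$ does not vanish identically on $(\sqrt3,\sqrt\ell)$.
\end{lemma}
\begin{proof}
We work near $a=\sqrt3$. For small complex $\mu$ with $|\arg(\pm\mu)|<5\pi/8$, let
\[
\Sigma_\pm=[s_0,|\mu|^{-1}]+\big\{s':|\arg s'|\le\pi/4,\ |\arg(\pm\mu s')|\le3\pi/8\big\}.
\]
Since $\pi\sin(\pi/8)>1$, the set $\Sigma_\pm$ stays at distance $s_0$ from the poles. We solve \eqref{eq:int} among functions that are continuous on $\Sigma_\pm$ and holomorphic in its interior. By Cauchy's theorem, the choice of the admissible ray does not matter.

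Let $U_\pm(\mu)$ be the value of the solution at $s_0$. It is holomorphic in $\mu$. Since $|z-1/s|\le C|\mu|$ on $\Sigma_\pm$, both $U_\pm(\mu)$ converge as $\mu\to0$ to the real value obtained for $\mu=0$. The corresponding point lies in $\cO_+$, so $\mathsf S$ extends holomorphically to a neighborhood of it. Evaluating $\mathsf S$ at $(z(s_0),U_\pm(\mu))$ gives bounded holomorphic functions $\mathsf s_\pm(\mu)$ on the two sectors. They agree with $\mathsf s$ for real $\pm\mu>0$.

For imaginary $\mu$, both solutions are defined on $[s_0,|\mu|^{-1}]$ and bounded by $\varrho$. Their difference grows in $s$ at a rate of at least $3/4$. Therefore
\[
|\mathsf s_+(\mu)-\mathsf s_-(\mu)|\le C\ee^{-1/(2|\mu|)}\qquad(\mu\in i\R).
\]
Suppose that one of $\mathsf s_\pm$ vanishes on its real ray. Then it vanishes identically, and the other is exponentially small on a ray inside its sector. In the variable $(\pm\mu)^{-4/5}$, the latter is bounded on a half-plane and decays faster than any exponential along an interior ray. By the Phragm\'en--Lindel\"of principle it vanishes too.

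Thus $\mathsf s\equiv0$ on $(\sqrt3,\sqrt\ell)$ would imply $\mathsf s\equiv0$ on $(0,\sqrt3)$, contrary to Lemma~\ref{lem:small-a}.
\end{proof}

\begin{lemma}\label{lem:nozero}
$\mathsf s$ has no zeros in some interval $(a_*,\sqrt\ell)$.
\end{lemma}
\begin{proof}
We work near $a=\sqrt\ell$, with $\mu>0$. The node is at $z=-\mu$. The map $s\mapsto z$ takes the strip $-\pi/(2\mu)<\operatorname{Im}s<0$ conformally onto the upper half-plane. It takes the lower edge of the strip onto $(-\mu,\mu)$.

On the part of the closed strip where $\operatorname{Re}s\ge s_0$ or $\operatorname{Im}s\le-s_0$, define $U$ by \eqref{eq:int} with $\vartheta=0$. By uniqueness, $U$ is real for real $z$ in this set, and on $(-\mu,\mu)$ it is the separatrix. Continue $U$ from the line $\operatorname{Im}s=-s_0$ in the direction $\ee^{3\pi i/4}$, so as to cover $\operatorname{Re}s\le-2s_0$. The bound $|U|\le\varrho/2$ persists, because $|U|$ decreases in that direction whenever $|U|>\sqrt2\varrho/4$. The part of the strip that is left out has $|s|\le3s_0$. Hence $U$ is defined and bounded on the upper half of a disc $|z|<\varrho'$, with $\varrho'$ independent of $\mu$.

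Suppose that $\mathsf s=0$ at a sequence $\mu_j\downarrow0$. The corresponding $U_j$ is then holomorphic at $-\mu_j$, and so it is also real on $(-\varrho',-\mu_j)$. By reflection, $U_j$ is holomorphic on the whole disc and bounded by $\varrho/2$. A subsequence converges on a smaller closed disc to a solution $U_0$ of \eqref{eq:sn} with $\mu=0$.

Let $\mathcal A^k$ be the space of functions holomorphic in the smaller disc and $C^k$ on its closure. Consider
\[
\mathcal N(U,\mu)=(z^2-\mu^2)\partial_zU+U-g(z,U,\mu)
\]
as a holomorphic map from a neighborhood of $(U_0,0)$ in $\mathcal A^1\times\mathbb C$ to $\mathcal A^0$. Its derivative in $U$ at $(U_0,0)$ is $z^2\partial_z+1-\partial_Ug$. This is a compact perturbation of $z^2\partial_z$, so it is Fredholm. It is injective, as one sees from the lowest Taylor coefficient of an element of its kernel.

Let $\mathbb P$ be a projection onto its range. By the implicit function theorem, the zeros of $\mathbb P\mathcal N$ near $(U_0,0)$ form a holomorphic curve $U(\mu)$, and $U(\mu_j)=U_j$ for large $j$. The holomorphic function $\mathcal N(U(\mu),\mu)$ vanishes at every such $\mu_j$, hence identically. For small $\mu>0$, the solution $U(\mu)$ is bounded by $\varrho$, so it is the separatrix. It is also analytic at the node. Thus $\mathsf s=0$ on an interval, contrary to Lemma~\ref{lem:watson}.
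\end{proof}

\subsection{Proof of Proposition~\ref{prop:profile}}
By Lemma~\ref{lem:nozero}, $\mathsf s$ has a fixed sign for large $\gamma$. So the resonant coefficients $\sigma=\mathsf s/\pi$ at all large integers $\gamma=n$ have the same sign. Let $\mathsf c_{\rm in}$ be the constant \eqref{eq:orbits} of the inner orbit. Evaluating \eqref{eq:orbits} at a fixed $X>0$, we get
\[
(\gamma-n)\,\mathsf c_{\rm in}\to\sigma\qquad\text{as }\gamma\to n .
\]
Hence $\mathsf c_{\rm in}$ has infinite limits of opposite signs at the two ends of each interval $n<\gamma<n+1$, and it vanishes somewhere inside. The constant of the separatrix is $\mathsf s/\sin\pi\gamma$, which is positive on every second interval. Choose such an interval with $n$ large, and a zero of $\mathsf c_{\rm in}$ in it.

The inner orbit then continues analytically through $P_2$ and enters $\cO_+$ below the separatrix. Along this curve $A$ is analytic at $P_2$. The value of $Z\xi'$ there is the weak eigenvalue divided by the slope, which is positive. So $P_2$ is crossed analytically at a finite radius $Z_{\rm s}$, with $m'<0$. Since $m'<0$ in $\cO_-$ and $1/m\sim cZ^2$ at the origin, the first part of (c) follows.

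For $m<1$, increasing $Z$ corresponds to backward time in \eqref{eq:des}. The orbit stays below the separatrix and cannot tend to the saddle. It therefore meets $m=m_1$ at some $\xi^\dagger\in(\xi_2,\xi_{\rm s})$. From then on it remains in
\[
\{\xi_2<\xi\le\xi^\dagger,\ 0<m\le m_1\}\cup\{0<\xi\le\xi_2,\ 0<m<1\}.
\]
Indeed, in the first set $A\ge1$ and $N\le N(\xi^\dagger)<\ell+1$. In the second set $A\ge P$, so that $N-(\ell+1)A\le-q-\ell P$. Thus $Zm'\le-cm$ in both sets, while $\xi'\le0$ for $\xi\ge\xi_2$.

It follows that the solution is global and that $m\to0$. Since $Z\xi'=\xi(1-P(\xi)+O(m))$, also $\xi\to1$. In the variables $(\xi-1,\sqrt m)$, the linearization at the limit point is $-r\,\mathrm{Id}$. By Poincar\'e's linearization theorem, both variables are analytic in $Z^{-r}$. Finally, $Z(\log\sqrt m)'=-r+O(Z^{-r})$ shows that $Z^r\sqrt m$ has a positive limit. This proves (a), (b) and (c). \qed

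\section{Velocity weights and collision estimates}\label{sec:coll}

We prove Proposition~\ref{prop:coll}. Assume $p\ge\ell+8$. We allow $\Lambda=\infty$, which means $w^2=M_0$, and we also write $w(e)$ for the weight as a function of the energy. The function $\Phi$ is concave and $p/(p+e)\le\Phi'\le1$. Therefore
\begin{equation}\label{eq:ratio}
\ee^{-e_*}\le\frac{w^2(e+e_*)}{w^2(e)}\le\Big(1+\frac{e_*}{p+e}\Big)^{-p}.
\end{equation}
This gives the last assertion of the proposition. Since $w^2=M_0$ for $e\le\Lambda$ and $\int_{e>\Lambda}(1+e)^3w^2\dd\zeta\le C\ee^{-\Lambda/2}$, it also gives \eqref{eq:orth}.

\subsection{Two estimates for the gain term}
Given $(\zeta,\zeta_*)$, the law of $\zeta'$ has a density with respect to $\dd\zeta'$, and so does that of $\zeta_*'$. Because $\delta\ge2$, it satisfies
\begin{equation}\label{eq:dens}
c\,|v'-v_*'|\,(I_*')_+^{\delta/2-1}E^{-\delta-1}\le CE^{-\ell/2}.
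\end{equation}
Let $\psi=(1+e)^{-\ell}$, which is integrable. We claim that
\[
\EE[\psi']=\EE[\psi_*']\le C(1+e+e_*)^{-\ell/2}.
\]
Indeed, $e+e_*=|\bar v|^2+E$. If $E\ge|\bar v|^2/4$, the claim follows from \eqref{eq:dens} and $\psi\le1$. Otherwise $|v'|\ge|\bar v|/2$, and it is immediate. Combining the claim with \eqref{eq:ratio}, we obtain
\begin{equation}\label{eq:J}
\int\frac{w^2(e+e_*)}{w^2(e)}\,\EE[\psi_*']\dd\zeta_*\le C\Big(\frac1{1+e}+\frac1p\Big)^{\ell/2},
\end{equation}
with $C$ independent of $p$ and $\Lambda$. For fixed $p$ and bounded $e$, the part of this integral with $e_*\ge s$ tends to zero as $s\to\infty$, uniformly in $\Lambda$.

The second estimate concerns nonnegative functions $F_1,F_2$ of $(\zeta,\zeta_*)$ and a function $g\ge0$ of $\zeta$:
\begin{multline}\label{eq:CS}
\Big(\iint|v-v_*|\,\EE[F_1'F_2']\,\frac gw\dd\zeta\dd\zeta_*\Big)^2\\
\le C\iint|v-v_*|F_1^2\dd\zeta\dd\zeta_*\cdot\int\langle v\rangle g^2\Big(\int\frac{\EE[(F_2')^2]}{w^2}\dd\zeta_*\Big)\dd\zeta .
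\end{multline}
To prove it, apply the Cauchy--Schwarz inequality after multiplying $F_1'$, and dividing $F_2'$, by $(\sqrt E/\langle v\rangle)^{1/2}$. In the second factor use $|v-v_*|\le2\sqrt E$. In the first factor use \eqref{eq:rev} together with
\[
\EE\big[\sqrt E/\langle v'\rangle\big]\le\EE\big[s_0^{-1/2}\big]<\infty .
\]
This bound holds because the mean of $|v'|^{-1}$ over a sphere is at most the inverse of its radius.

\subsection{The bilinear estimate}
Suppose $e_*'\le e'$. By concavity,
\[
\Phi(e')+\Phi(e_*')-\Phi(e+e_*)\ge2\Phi(e_*')-\Phi(2e_*')\ge p\log^+(e_*'/\Lambda).
\]
By symmetry, in all cases $(w'w_*')^2\le C\Lambda^\ell w^2(e+e_*)(\psi'+\psi_*')$. Write $h_i=wg_i$, and use \eqref{eq:CS} with $F_1=|g_1g_{2*}|$ and $F_2=ww_*$. Then \eqref{eq:J} gives \eqref{eq:bil} for $Q^+$. For $Q^-$ it follows from the pointwise bound of $\nu[h_2]$ by $C\langle v\rangle|h_2|$.

\subsection{Coercivity}
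Let $\nu=\nu[M_0]\asymp\langle v\rangle$, and write $w^{-1}L(wg)=\nu g-\mathcal K_\Lambda g$, where
\[
\mathcal K_\Lambda g=2w^{-1}Q^+(wg,M_0)-w^{-1}M_0\,\nu[wg].
\]
Operator norms below are taken from $L^2(\langle v\rangle\dd\zeta)$ to $L^2(\langle v\rangle^{-1}\dd\zeta)$. Let $\chi_s=\mathbf 1_{e\le s}$. We claim that, uniformly for $p\le\Lambda\le\infty$,
\begin{equation}\label{eq:tail}
\|\mathcal K_\Lambda-\chi_s\mathcal K_\Lambda\chi_s\|\le Cp^{-\ell/4}+o(1)\qquad(s\to\infty).
\end{equation}
The second term of $\mathcal K_\Lambda$ has a kernel bounded by $\langle v\rangle\langle v_*\rangle\ee^{-e/2}(1+e_*/p)^{-p/2}$, so it contributes $o(1)$.

For the first term, apply \eqref{eq:CS} with $F_1=|g|\ee^{-e_*/4}$ and $F_2=w\ee^{-3e_*/4}$. By \eqref{eq:ratio}, $(F_2')^2\le Cw^2(e+e_*)\psi_*'$. Then \eqref{eq:J} bounds the part with output energy $e>p$ by $Cp^{-\ell/4}$. If the output energy is at most $p$ and the input energy exceeds $s$, then $e_*\ge s-p$, and this part is $o(1)$. This proves \eqref{eq:tail}, for each of the two terms separately.

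For $s\le\Lambda$, the operator $\chi_s\mathcal K_\Lambda\chi_s$ does not depend on $\Lambda$. Its kernel is bounded: by \eqref{eq:dens}, the gain part is at most $C_s\int E^{(1-\ell)/2}\ee^{-e_*}\dd\zeta_*\le C_s'$. This proves \eqref{eq:gain} for large $p$. It also shows that $\mathcal K_\infty$ is compact, since $p$ is arbitrary when $\Lambda=\infty$.

By \eqref{eq:rev}, for $g=\sqrt{M_0}\,\varphi$ we have
\[
\int g(\nu-\mathcal K_\infty)g\dd\zeta=\frac14\iint|v-v_*|M_0M_{0*}\,\EE(\varphi'+\varphi_*'-\varphi-\varphi_*)^2\dd\zeta\dd\zeta_* .
\]
If this vanishes, then $\varphi+\varphi_*$ is almost everywhere a function of $(v+v_*,e+e_*)$. In the coordinates $(v,e)$, the distributional gradient of $\varphi$ is then constant, so $\varphi\in\operatorname{span}\Psi$. By compactness,
\[
\int g(\nu-\mathcal K_\infty)g\dd\zeta\ge3c_0\int\langle v\rangle g^2\dd\zeta-C\Big|\int\Psi\sqrt{M_0}\,g\dd\zeta\Big|^2 .
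\]
By \eqref{eq:tail}, we can choose $p$, then $s$, and then $\Lambda_0\ge s$ so that $\|\mathcal K_\Lambda-\mathcal K_\infty\|\le c_0$ for $\Lambda\ge\Lambda_0$. If $\Pi(wg)=0$, the last term above is at most $C\ee^{-\Lambda/2}\int g^2\dd\zeta$. Increasing $\Lambda_0$, we obtain \eqref{eq:coer}. \qed

\section{The Euler linearization}\label{sec:euler}

In the energy identity for $d^k\nabla^kW$, the terms proportional to $k$ are
\[
\mathfrak q_k=\nabla^kW\cdot\big(\partial_t\log d+\sA^i\partial_i\log d\big)\nabla^kW-\partial_j\nabla^{k-1}W\cdot(\partial_j\sA^i)\,\partial_i\nabla^{k-1}W .
\]

\begin{lemma}\label{lem:damp}
There is $c_1>0$, independent of $k\ge1$, such that for radial $W$ and $|x|\le1$,
\[
d^{2k}\mathfrak q_k\le-c_1\omega\,d^{2k}|\nabla^kW|^2+C_k\,\omega[W]_{k-1}^2 .
\]
\end{lemma}
\begin{proof}
For $|x|\le1$ we have
\begin{align*}
r(T-t)\,\partial_j\sA^i&=\partial_{y_j}\bar\sA^i-\delta_{ij},\\
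r(T-t)\big(\partial_t\log d+\sA^i\partial_i\log d\big)&=\bar\sA^i\partial_{y_i}\log\phi-1 .
\end{align*}
The last terms cancel in $\mathfrak q_k$. Also $\omega\asymp\langle Z\rangle^{-r}/(T-t)$. At $y=0$ we have $\nabla\phi=0$ and $\partial_{y_j}\bar\sA^i=\cV'(0)\delta_{ij}$, with $\cV'(0)>0$. By continuity, the lemma holds for $Z\le Z_0$, where $Z_0>0$ is independent of $k$.

For $Z\ge Z_0$ we have $|x|\ge cd$. With $n=x/|x|$, radial symmetry gives
\[
\nabla^kW=n^{\otimes k}\otimes\partial_{|x|}^kW+O_k\big(d^{-k}[W]_{k-1}\big).
\]
On the leading term, $r(T-t)\mathfrak q_k$ is the quadratic form of the matrix
\[
(\phi'/\phi-\partial_Z)\big(\cV+\cC\,n_i\mathsf E^i\big).
\]
The eigenvalues of $n_i\mathsf E^i$ are $0$ and $\pm1$. So \eqref{eq:phi}, \eqref{eq:symbol} and Young's inequality complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:euler}]
The system $\partial_\tau W=\mathcal LW$ is symmetric hyperbolic, and $n_i\bar\sA^i\ge\cV-\cC>0$ on $\partial B$. Thus no boundary condition is needed. Extending the data and the coefficients outside $B$ defines a strongly continuous semigroup on each $H^k_{\rm rad}(B)$.

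Dropping the boundary term, which has a favorable sign, we get from Lemma~\ref{lem:damp}
\[
\frac{\dd}{\dd\tau}\int_B\phi^{2k}|\nabla_y^kW|^2\dd y\le(C-ck)\int_B\phi^{2k}|\nabla_y^kW|^2\dd y+C_k\|W\|_{H^k}\|W\|_{H^{k-1}},
\]
with $c$ and $C$ independent of $k$. For large $k$, interpolation and the $L^2$ estimate give
\[
\|\ee^{\tau\mathcal L}W\|_{H^k}\le C_k\ee^{-\tau}\|W\|_{H^k}+C_{k,\tau}\|W\|_{L^2}.
\]
The embedding $H^k(B)\subset L^2(B)$ is compact, so the essential norm of $\ee^{\tau\mathcal L}$ is at most $C_k\ee^{-\tau}$. For $\kappa<1$ the semigroup $\ee^{\tau(\mathcal L+\kappa)}$ is therefore quasi-compact. By \cite[Theorem V.3.1]{EN}, it splits into an exponentially decaying part and a finite-rank part. The latter belongs to the finitely many eigenvalues of $\mathcal L+\kappa$ with nonnegative real part. It remains to exclude the discrete set of $\kappa$ for which one of these real parts is zero.
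\end{proof}

\section{The energy estimates}\label{sec:energy}

On $[0,t_1]$, the Cauchy problem for $DR+\eps^{-1}LR=\cG$ is well posed in $C_tL^2_x\cH\cap L^2_{t,x}\cH_+$. This follows from \eqref{eq:id}, \eqref{eq:gard} and Lions' version of the Lax--Milgram lemma. Difference quotients propagate $K$ derivatives in $x$. The identity \eqref{eq:id} is valid whenever $g\in L^2_{t,x}\cH_+$ and $Dg\in L^2_{t,x}\cH_-$, as one sees by truncating in $\zeta$. This covers every use of it below.

Write $R=JW+H$ with $W=\Pi R$. Then
\begin{align}
\partial_tW+\sA^i\partial_iW+\mathsf BW&=\Pi\cG-\Pi(v\cdot\nabla H),\label{eq:W}\\
DH+\eps^{-1}LH&=(1-J\Pi)\big(\cG-v_iJ\partial_iW-(DJ)W\big)+J\Pi(v\cdot\nabla H).\label{eq:H}
\end{align}
By \eqref{eq:symbol}, the scaled derivatives $d^j\nabla^j$ of $J$ and $\Pi$ are uniformly bounded. In particular, $[R]_K\asymp[W]_K+[H]_K$, and similarly for $[R]_{K,+}$. Define
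\begin{gather*}
\Lambda_j=\Lambda^{(\ell+1)(K-j)},\qquad \mathfrak h^2=\sum_{j\le K}\Lambda_jd^{2j}|\nabla^jH|_+^2,\\
\mathfrak D=\omega\big([W]_K^2+\Kn^{-1}\mathfrak h^2\big),\qquad \mathfrak S=\omega^{-1}\big([\Pi\cG]_K^2+\Kn^{2/3}[\cG]_{K,-}^2\big).
\end{gather*}
Call a term \emph{negligible} if, for each $\varsigma>0$, it is at most $\varsigma\mathfrak D+C_\varsigma\mathfrak S$ when $\eps$ is small. Since $\Lambda=(\log\Kn)^2$, the following terms are negligible:
\begin{equation}\label{eq:negl}
\begin{gathered}
\omega\Lambda^C\mathfrak h\big([W]_K+\mathfrak h\big),\qquad \frac{\omega\,\mathfrak h^2}{\Kn\,\Lambda^{1/2}},\qquad \frac{\omega\Lambda^C\ee^{-\Lambda/4}}{\Kn}\big([W]_K+\mathfrak h\big)^2,\\
[\Pi\cG]_K\big([W]_K+\mathfrak h\big),\qquad \Lambda^C[\cG]_{K,-}\big(\mathfrak h+\ee^{-\Lambda/4}[W]_K\big).
\end{gathered}
\end{equation}
We write $\mathcal R$ for the integral of a negligible term against $\Omega\dd x$.

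\begin{lemma}\label{lem:energy}
Let $K$ be large and $b\in(2/3,1)$. For small $\eps$ and $T$, there is an energy
\[
\mathcal E\asymp\int\Big([W]_K^2+\sum_{j\le K}\Lambda_jd^{2j}|\nabla^jH|^2\Big)\Omega\dd x
\]
such that every invariant solution satisfies
\begin{equation}\label{eq:energy}
\mathcal E'+c\int\mathfrak D\,\Omega\dd x\le C\mathcal E+C\int_{Z\le Z_1}\omega|W|^2\Omega\dd x+C\int\mathfrak S\,\Omega\dd x .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the collision terms.} By Leibniz's rule, \eqref{eq:coer} and \eqref{eq:bil},
\begin{multline*}
\eps^{-1}d^{2j}\langle\nabla^j(LH),\nabla^jH\rangle\\
\ge\frac\omega\Kn\Big(c\,d^{2j}|\nabla^jH|_+^2-C\Lambda^{\ell/2}d^j|\nabla^jH|_+\sum_{i<j}d^i|\nabla^iH|_+\Big).
\end{multline*}
For $i<j$ we have $\Lambda_j\Lambda^{\ell/2}\le\Lambda^{-1/2}(\Lambda_i\Lambda_j)^{1/2}$. So the sum over $j\le K$ with the weights $\Lambda_j$ is at least $c\,\omega\Kn^{-1}\mathfrak h^2$, up to a negligible term.

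For $j<K$, apply $d^j\nabla^j$ to the right side of \eqref{eq:H}. The result is bounded in $|\cdot|_-$ by $C\omega([W]_K+\mathfrak h)+C[\cG]_{K,-}$. Now use \eqref{eq:id} with $g=\nabla^jH$ and $\varpi=\Lambda_jd^{2j}\Omega$. By \eqref{eq:Dw}, all terms other than the collision term are negligible.

\emph{Step 2: the top order.} Let $G=J\nabla^KW+\nabla^KH$. By \eqref{eq:orth}, $|G|^2\asymp|\nabla^KW|^2+|\nabla^KH|^2$. Apply $\nabla^K$ to \eqref{eq:W} and \eqref{eq:H}. Since $J\sA^i=J\Pi v_iJ$, the derivatives of order $K+1$ cancel in $DG$, and
\[
DG+\eps^{-1}\nabla^K(LH)=(DJ-J\mathsf B)\nabla^KW-J[\nabla^K,\sA^i]\partial_iW+JS_1+S_2 .
\]
Here $S_1$ collects the remaining terms from \eqref{eq:W}, and $S_2$ those from \eqref{eq:H}. They satisfy
\begin{align*}
d^K|S_1|&\le C\omega([W]_{K-1}+\mathfrak h)+[\Pi\cG]_K,\\
d^K|S_2|_-&\le C\omega([W]_K+\mathfrak h)+C[\cG]_{K,-}.
\end{align*}
The operator $1-J\Pi$ and all its derivatives take values in the functions with zero moments. Hence $\Pi S_2=0$, and likewise $\Pi\nabla^K(LH)=0$.

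Use \eqref{eq:id} with $g=G$ and $\varpi=d^{2K}\Omega$. The pairing of $\nabla^K(LH)$ with $\nabla^KH$ was estimated in Step 1. By \eqref{eq:orth}, the pairings of $S_2$ and $\nabla^K(LH)$ with $J\nabla^KW$ carry a factor $\ee^{-\Lambda/4}$, so they are negligible. Every other term that contains $H$ or $\cG$ also appears in \eqref{eq:negl}.

It remains to treat the terms quadratic in $W$. By \eqref{eq:orth}, the weight $d^{2K}$ and the commutator together contribute
\[
Kd^{2K}\mathfrak q_K+O_K\big(\omega[W]_{K-1}[W]_K\big),
\]
up to negligible terms. The terms that come from $DJ$, $\mathsf B$ and $D\log(\Omega\theta^{-\ell}w^{-2})$ are at most $C_0\omega d^{2K}|\nabla^KW|^2$, by \eqref{eq:Dw} and the decay of $M$. The constant $C_0$ is independent of $K$, $b$ and $\eps$.

Take $K$ so that $c_1K\ge C_0+1$. Use Lemma~\ref{lem:damp} for $|x|\le1$. For $|x|\ge1$ the rate $\omega$ is bounded, so these terms contribute at most $C\mathcal E$. Interpolation on the balls $B'$ gives, for every $\varsigma>0$,
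\[
\int\omega[W]_{K-1}^2\Omega\dd x\le\varsigma\int\omega d^{2K}|\nabla^KW|^2\Omega\dd x+C_\varsigma\int\omega|W|^2\Omega\dd x .
\]
Let $\mathcal E_1=\int\big(d^{2K}|G|^2+\sum_{j<K}\Lambda_jd^{2j}|\nabla^jH|^2\big)\Omega\dd x$. Steps 1 and 2 yield
\begin{equation}\label{eq:E1}
\mathcal E_1'+c\int\mathfrak D\,\Omega\dd x\le C\mathcal E+C\int\omega|W|^2\Omega\dd x+\mathcal R .
\end{equation}

\emph{Step 3: the zeroth order.} Let $\psi=\langle y\rangle^{-r}$. For $Z\ge Z_1$ and $|x|\le1$,
\[
\partial_t\psi+\sA^i\partial_i\psi=\frac{\psi'(Z)}{r(T-t)}\big(\cV+\cC\,n_i\mathsf E^i\big)\le-c\,\omega,
\]
because $\cV-\cC\ge cZ$ there. For $Z\le Z_1$ the left side is $O(\omega)$, and for $|x|\ge1$ it is bounded. Let $\mathcal E_0=\int\ee^{A_1\psi}|W|^2\Omega\dd x$. If $A_1$ is a large fixed constant, \eqref{eq:W} gives
\[
\mathcal E_0'+\int\omega|W|^2\Omega\dd x\le C\mathcal E+C\int_{Z\le Z_1}\omega|W|^2\Omega\dd x+\mathcal R .
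\]
Set $\mathcal E=\mathcal E_1+A_2\mathcal E_0$ with $A_2$ large. Adding $A_2$ times the last inequality to \eqref{eq:E1} and absorbing $\mathcal R$, we obtain \eqref{eq:energy}.
\end{proof}

\section{Correction of the unstable modes}\label{sec:modes}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Fix $K\ge6$ so that Lemma~\ref{lem:energy} holds and Proposition~\ref{prop:euler} holds with $k=K-1$. Then fix $b\in(2/3,1)$ so that Proposition~\ref{prop:euler} applies with $\kappa=b\eta$. Smooth radial fields supported in $\{|y|<2Z_1\}$ restrict to a dense subspace of $H^{K-1}_{\rm rad}(B)$. We can therefore choose a space $\mathcal Z$ of such fields that $P_{\rm u}$ maps isomorphically onto the range of $P_{\rm u}$.

Let $R$ solve \eqref{eq:lin} on $[0,t_1]$ for some $W_{\rm in}\in\mathcal Z$. Let $[\tau_0,\tau_1]$ be the corresponding interval of $\tau$, and write $\|\cdot\|$ for the norm of $H^{K-1}(B)$. By \eqref{eq:W}, the field $\mathsf W=\eps^{-b}\ee^{\kappa\tau}W|_B$ solves
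\[
\partial_\tau\mathsf W=(\mathcal L+\kappa)\mathsf W+\mathsf g,\qquad \mathsf g=\eps^{-b}\ee^{\kappa\tau}r(T-t)\big(\Pi\cG-\Pi(v\cdot\nabla H)\big).
\]
On $B$ we have $d\asymp\ee^{-\tau}$ and $\omega\Omega\dd x\dd t\asymp\eps^{-2b}\ee^{2\kappa\tau}\dd y\dd\tau$. Put
\[
\mathcal D=\int_0^{t_1}\!\!\int\mathfrak D\,\Omega\dd x\dd t,\qquad \mathcal I=\|\cG\|_Y^2+\|R_{\rm in}\|_{\rm in}^2 .
\]
Since $\Kn\le C\eps$, we get $\int_{\tau_0}^{\tau_1}\|\mathsf g\|^2\dd\tau\le C(\mathcal I+\eps\mathcal D)$.

We integrate the equation for $P_{\rm u}\mathsf W$ backward from $\tau_1$. By Proposition~\ref{prop:euler} and the choice of $\mathcal Z$, this controls $W_{\rm in}$. We then integrate the equation for $(1-P_{\rm u})\mathsf W$ forward from $\tau_0$. The result is
\[
\|W_{\rm in}\|_*^2+\int_{\tau_0}^{\tau_1}\|\mathsf W\|^2\dd\tau\le C\big(\mathcal I+\eps\mathcal D+\|P_{\rm u}\mathsf W(\tau_1)\|^2\big).
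\]
The integral on the left controls the time integral of the local term in \eqref{eq:energy}. Moreover, $\mathcal E(0)\le C(\|W_{\rm in}\|_*^2+\mathcal I)$. We apply Gr\"onwall's inequality to \eqref{eq:energy}, using $T\le1$, and absorb $\eps\mathcal D$. This gives
\begin{equation}\label{eq:apriori}
\|W_{\rm in}\|_*^2+\sup_{[0,t_1]}\mathcal E+\mathcal D\le C\big(\mathcal I+\|P_{\rm u}\mathsf W(\tau_1)\|^2\big),
\end{equation}
with $C$ independent of $t_1$.

When $\cG=0$ and $R_{\rm in}=0$, \eqref{eq:apriori} shows that the linear map $W_{\rm in}\mapsto P_{\rm u}\mathsf W(\tau_1)$ is injective. It acts between spaces of the same finite dimension, so it is bijective. For general data we can therefore choose $W_{\rm in}=W_{\rm in}(t_1)$ so that $P_{\rm u}\mathsf W(\tau_1)=0$. These fields are bounded by \eqref{eq:apriori}, and they converge along a sequence $t_1\uparrow T$. By continuous dependence, the solution for the limit satisfies \eqref{eq:apriori} without the last term on every compact subinterval of $[0,T)$. This proves existence and the estimate.

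Finally, let $R\in X$ be a solution with $\cG=0$ and $R_{\rm in}=0$. Then $\int_{\tau_0}^\infty\|\mathsf W\|^2\dd\tau<\infty$, so the right side of \eqref{eq:apriori} tends to zero along a sequence $\tau_1\to\infty$. Hence $W_{\rm in}=0$ and $R=0$.
\end{proof}

\end{document}
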